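\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{claim}{Claim}

\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\newcommand{\HH}{\mathbb{H}^3}
\newcommand{\SL}{\mathrm{SL}(2,\mathbb{C})}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\RR}{\mathcal{R}}
\DeclareMathOperator{\tr}{tr}

\title[A polynomial time homeomorphism test]{A polynomial time homeomorphism test for hyperbolic 3-manifolds given by Heegaard diagrams of fixed genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give an algorithm that decides whether two Heegaard diagrams of closed orientable hyperbolic 3-manifolds represent the same manifold, and that runs in polynomial time in each fixed genus. For hyperbolic manifolds given by triangulations with $t$ tetrahedra the algorithm takes time $2^{O(t)}$, which improves the bound $2^{2^{t^{O(t)}}}$ of Scull \cite{Sc}.
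\end{abstract}

\maketitle

\section{Introduction}

Our main result, Theorem \ref{main}, is that in each fixed genus one can decide in polynomial time whether two Heegaard diagrams of closed orientable hyperbolic 3-manifolds represent the same manifold. Comparing the two splittings does not settle this question. A genus $g$ splitting of distance greater than $2g$ is the only splitting of that genus \cite{ST}. But Berge \cite{B} found two genus two diagrams, with 121 and 149 intersection points, that are the minimal diagrams of distinct distance three splittings of one manifold, and he passed through genus four to see that the manifolds agree. The ways in which two genus two splittings of a manifold can differ are catalogued in \cite{RS} and \cite{BS}. Our algorithm needs no such catalogue. It also compares manifolds triangulated by $t$ tetrahedra in time $2^{O(t)}$, and hyperbolic links with $c$ crossings in time $2^{O(c)}$.

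Sela \cite{Se} showed that homeomorphism of closed hyperbolic 3-manifolds is decidable, and Manning \cite{Ma} showed how to compute the hyperbolic structure. Kuperberg \cite{K} proved that the homeomorphism problem for all closed orientable 3-manifolds is elementary recursive. The best explicit bound we know of in the hyperbolic case is Scull's $2^{2^{t^{O(t)}}}$ \cite{Sc}. Like Manning and Scull, we begin by solving polynomial equations. The new ingredients are a folding procedure, which finds the short elements of the fundamental group while certifying that a representation is discrete and faithful, and a bound on the size of the numbers this procedure produces. As in \cite{Sc}, the manifolds are assumed to be hyperbolic. We do not test this assumption, and we do not treat other manifolds.

\section{Preliminaries}

Throughout, $M$ is a closed connected oriented 3-manifold. A \emph{triangulation} of $M$ is a description of $M$ as a finite set of tetrahedra with faces glued in pairs by affine maps. A \emph{Heegaard diagram} $(\Sigma;\alpha,\beta)$ of genus $g$ consists of a genus $g$ Heegaard surface $\Sigma$ and the boundaries $\alpha$ and $\beta$ of complete sets of cutting disks for its two handlebodies, isotoped to meet minimally. Following \cite{B}, the \emph{complexity} of the diagram is the number $n$ of points of $\alpha\cap\beta$. A diagram is given to an algorithm as a triangulation of $\Sigma$, with $O(n+g)$ triangles, that has $\alpha\cup\beta$ in its 1-skeleton. \emph{Time} is the number of bit operations, and all implied constants are universal.

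It is convenient to have one format for both kinds of input. A \emph{labelled triangulation} of $M$ of \emph{size} $\ell$ consists of:
\begin{enumerate}
\item a triangulation $K$ of $M$ with at most $2^\ell$ tetrahedra;
\item a presentation of a group $\pi$ with at most $\ell$ generators and at most $\ell$ relators, each relator having length at most three;
\item for each oriented edge of $K$, a word of length at most $2^\ell$ in these generators, with inverse words for opposite orientations.
\end{enumerate}
We require that reading the words along closed edge paths gives a well-defined isomorphism $\pi_1(M)\to\pi$, and we identify the two groups. The labels then describe the universal cover $\widetilde K$. One can choose a lift $\tilde x$ of each vertex $x$ so that an edge from $x$ to $y$ with label $w$ lifts to an edge from $\tilde x$ to $w\tilde y$.

When a labelled triangulation of size $\ell$ is under discussion, we call a quantity \emph{moderate} if it is at most $2^{O(\ell)}$. Any fixed polynomial in moderate quantities is moderate.

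\begin{rem}
By \cite{He} and geometrization, every diagram of a splitting of distance at least three represents a hyperbolic manifold. So our results apply to all genus two diagrams that satisfy the rectangle criterion of \cite{B}.
\end{rem}

\subsection{The size of a hyperbolic manifold}

We regard $\HH$ as the set of positive definite Hermitian $2\times2$ matrices up to positive scalars. An invertible matrix $A$ acts by $P\mapsto APA^*$, and the base point $o$ is the identity matrix. If $\langle P,Q\rangle$ is the real symmetric bilinear form with $\langle P,P\rangle=\det P$, then
\begin{equation}\label{distance}
\cosh d(P,Q)=\frac{\langle P,Q\rangle}{\sqrt{\det P\,\det Q}}.
\end{equation}
The convex hull of a finite set of points consists of their nonzero combinations with nonnegative coefficients. The \emph{displacement} of $A$ is $d(o,Ao)$.

A representation $\rho:\pi\to\SL$ is \emph{geometric} if it makes $\pi$ act freely and properly discontinuously on $\HH$. If $M$ is hyperbolic and $\rho$ is geometric, then $\HH/\rho(\pi)$ is isometric to $M$ by Mostow rigidity.

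\begin{lem}\label{orbits}
Suppose $M$ is hyperbolic and $\pi_1(M)$ has a presentation with at most $\ell$ relators, each of length at most three. Then the diameter of $M$ is $O(\ell)$. Under a geometric representation, any ball of radius $R$ in $\HH$ contains at most $2^{O(\ell+R)}$ points of each orbit.
\end{lem}

\begin{proof}
The first statement is the diameter bound of Agol and Liu \cite{AL}. A sufficiently short closed geodesic of length $\lambda$ has an embedded tubular neighborhood of radius at least $\frac12\log(1/\lambda)-O(1)$ \cite{Me}, and this radius is at most the diameter. So every closed geodesic has length at least $\lambda_0=2^{-O(\ell)}$. The open balls of radius $\lambda_0/2$ about the points of an orbit are disjoint, and comparing volumes gives the second statement.
\end{proof}

\subsection{Algebraic numbers}

A real number field $F=\mathbb{Q}(\theta)$ is specified by the minimal polynomial of $\theta$ and a rational interval isolating $\theta$. An element of $F(i)$ is stored as a pair of rational polynomials in $\theta$ of degree less than $[F:\mathbb{Q}]$. The \emph{size} of such data is its number of bits. Arithmetic, determining the sign of an element of $F$, and forming the compositum of two such fields all take polynomial time; see \cite{BPR} and \cite{LLL}. So, by \eqref{distance}, distances can be compared exactly.

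We write $h$ for the absolute logarithmic Weil height \cite{BG}. If $F$ has a description of moderate size, then an element of $F(i)$ has moderate size if and only if it has moderate height. In that case its absolute value, if nonzero, has a logarithm of moderate magnitude. For nonzero algebraic numbers,
\[
h(x^k)=|k|h(x),\qquad h(xy)\le h(x)+h(y),\qquad h(x+y)\le h(x)+h(y)+\log2 .
\]
If $z^2-xz+1=0$, then $h(z)\le h(x)+\log 2$. The height of a $2\times2$ matrix is the height of the projective point whose coordinates are $1$ and the four entries. It satisfies
\begin{equation}\label{product}
h(AB)\le h(A)+h(B)+\log 2 .
\end{equation}

We use the following result of real algebraic geometry.

\begin{thm}[{\cite[Chapters 12 and 13]{BPR}}]\label{sampling}
Suppose $Q\in\mathbb{Z}[X_1,\dots,X_k]$ has degree at most six and coefficients of at most $\tau$ bits. In time $(\tau2^k)^{O(1)}$ one can compute a finite set of points meeting every connected component of the real zero set of $Q$. Each point is given by a real number field and $k$ elements of that field.
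\end{thm}

(In \cite{BPR} each point is given by rational functions of a real root of an integer polynomial. Factoring that polynomial \cite{LLL} gives the form stated here.)

\section{Geometric representations and joined markers}\label{folding section}

Suppose $K$ is a triangulation of $M$, and $\rho:\pi\to\SL$ is any representation of $\pi=\pi_1(M)$. Send the vertices of $\widetilde K$ equivariantly to positive definite Hermitian matrices of determinant one, and extend linearly over each simplex. We call the resulting equivariant map $f:\widetilde K\to\HH$ a \emph{straight map}. It takes each tetrahedron onto the convex hull of the images of its vertices.

Define $r$ by $\cosh 2r=250$, so that $r>3$. A \emph{system of markers} for $f$ is a set $\VV$ on which $\pi$ acts freely with finitely many orbits, together with an equivariant assignment to each marker $v\in\VV$ of a tetrahedron $\sigma(v)$ of $\widetilde K$ and a \emph{position} in $f(\sigma(v))$. Let $B_v$ be the open ball of radius $r$ about the position of $v$. We require that, for each tetrahedron $\sigma$, the balls $B_v$ with $\sigma(v)=\sigma$ cover $f(\sigma)$. Distinct markers may have the same position.

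Two markers $u$ and $v$ are \emph{near} if $B_u\cap B_v\ne\emptyset$. Being \emph{joined} is the smallest relation on $\VV$ with the following properties.
\begin{enumerate}
\item[(J1)] If $u$ and $v$ are near, and $\sigma(u)$ and $\sigma(v)$ are equal or share a face, then $u$ is joined to $v$.
\item[(J2)] If $u$ is joined to $v$, $v$ is joined to $w$, and $u$ and $w$ are near, then $u$ is joined to $w$.
\end{enumerate}
This relation is reflexive, symmetric and invariant under $\pi$. Joined pairs can be generated mechanically from the two rules. Near pairs, in contrast, could involve group elements that are very long words in the given generators. The next theorem says that for a geometric representation the two kinds of pairs are the same.

\begin{thm}\label{folding}
Suppose $M$ is aspherical. Then the joined pairs of markers fall into finitely many $\pi$-orbits if and only if $\rho$ is geometric. When this happens, the balls $B_v$ cover $\HH$, and any two markers that are near are joined.
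\end{thm}

\begin{proof}
If $\rho$ is geometric, then even the near pairs fall into finitely many orbits. So suppose the joined pairs fall into finitely many orbits.

Take the disjoint union of the balls $\{v\}\times B_v$, and identify $(u,y)$ with $(v,y)$ whenever $u$ and $v$ are joined and $y\in B_u\cap B_v$. This is an equivalence relation by (J2). Let $Y$ be the quotient space. The group $\pi$ acts on $Y$, and there is an equivariant map $q:Y\to\HH$ with $q(v,y)=y$.

\begin{claim}\label{manifold}
$Y$ is a 3-manifold, $q$ is a local homeomorphism, and $\pi$ acts freely and properly discontinuously on $Y$.
\end{claim}

\begin{claim}\label{closed}
$Y$ is connected and $Y/\pi$ is closed.
\end{claim}

\begin{proof}[Proof of Claim \ref{manifold}]
Each ball $\{v\}\times B_v$ maps homeomorphically onto an open set $Y_v\subset Y$, and $q$ takes $Y_v$ homeomorphically onto $B_v$. The sets $Y_u$ and $Y_v$ meet only if $u$ and $v$ are joined. Points of $Y$ with different images under $q$ have disjoint neighborhoods. If $(u,y)$ and $(v,y)$ are different points of $Y$, then $u$ and $v$ are not joined, so $Y_u$ and $Y_v$ are disjoint neighborhoods of them. Thus $Y$ is Hausdorff, and so it is a manifold.

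For fixed $u$ and $v$, the pairs $(u,\gamma v)$ lie in different orbits for different $\gamma\in\pi$. Hence $Y_u$ meets $\gamma Y_v$ for only finitely many $\gamma$, and the action is properly discontinuous. It is free because $M$ is aspherical, so that $\pi$ has no torsion.
\end{proof}

\begin{proof}[Proof of Claim \ref{closed}]
Given a point $x$ of a tetrahedron $\sigma$, choose $v$ with $\sigma(v)=\sigma$ and $f(x)\in B_v$, and put $\hat f(x)=(v,f(x))\in Y$. By (J1), this does not depend on $v$, and the definitions on two tetrahedra agree along a common face. So $\hat f:\widetilde K\to Y$ is a continuous equivariant map. Its image meets every $Y_v$, so $Y$ is connected.

Since $\widetilde K$ is contractible, Claim \ref{manifold} gives an equivariant map $Y\to\widetilde K$. These two maps descend to maps
\[
M\longrightarrow Y/\pi\longrightarrow M .
\]
Their composition lifts to an equivariant self-map of $\widetilde K$, so it is homotopic to the identity. It follows that $H_3(Y/\pi;\mathbb{Z})\neq0$. Therefore the connected 3-manifold $Y/\pi$ is closed.
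\end{proof}

Now pull the metric of $\HH$ back to $Y$. It is invariant under $\pi$, so it is complete by Claim \ref{closed}. Then the local isometry $q$ is a covering map, and hence an isometry onto $\HH$. By Claim \ref{manifold}, $\rho$ is geometric. The balls $B_v$ cover $\HH$ because $q$ is onto. Finally, if $y\in B_u\cap B_v$, then $(u,y)$ and $(v,y)$ are the same point of $Y$ because $q$ is injective, and so $u$ and $v$ are joined.
\end{proof}

\begin{rem}
Rule (J2) is modelled on Stallings' folding of graphs \cite{St}. The last paragraph of the proof is the usual argument for Poincar\'e's polyhedron theorem. Claim \ref{closed} takes the place of checking the hypotheses of that theorem.
\end{rem}

\section{An algorithm for the homeomorphism problem}

\begin{thm}\label{main}
There is an algorithm which, given closed oriented hyperbolic 3-manifolds $M$ and $M'$, decides whether they are homeomorphic, and whether there is an orientation preserving homeomorphism between them. It takes time
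\begin{enumerate}
\item $n^{O(g^3)}$, if the manifolds are given by Heegaard diagrams of genus at most $g$ and complexity at most $n$;
\item $2^{O(t)}$, if they are given by triangulations with at most $t$ tetrahedra.
\end{enumerate}
\end{thm}

\begin{proof}
In case (1), Proposition \ref{from diagram} converts the input into labelled triangulations of size $\ell=O(g^3\log n)$. (A diagram of a hyperbolic manifold has genus and complexity at least two.) In case (2), Lemma \ref{from triangulation} does so with $\ell=O(t)$. Proposition \ref{compare} then decides in time $2^{O(\ell)}$ whether there is an orientation preserving homeomorphism. Repeating this with the orientation of $M'$ reversed answers the other question.
\end{proof}

The two conversions are carried out in the next two subsections. Section \ref{deriving} leads up to Proposition \ref{compare}.

\subsection{Labelling a triangulation}

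\begin{lem}\label{from triangulation}
From a triangulation with $t$ tetrahedra one can compute, in polynomial time, a labelled triangulation of size $O(t)$.
\end{lem}

\begin{proof}
Take one generator for each edge, and use it as the label of that edge. Take a relator of length three for each triangle, and a relator of length one for each edge of a maximal tree in the 1-skeleton.
\end{proof}

\subsection{Short presentations from Heegaard diagrams}

The relators read from a diagram have total length $n$. They can be compressed greatly because they come from disjoint simple curves. This idea is due to Agol, Hass and Thurston \cite{AHT}, and related estimates appear in \cite{DW} and \cite{EN}. We prove the form we need using Rauzy induction \cite{R}, with its steps grouped as in \cite{Z}.

\begin{prop}\label{from diagram}
From a Heegaard diagram of genus $g\ge2$ and complexity $n\ge2$ one can compute, in polynomial time, a labelled triangulation of size $O(g^3\log n)$.
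\end{prop}

\begin{proof}
Let $x_1,\dots,x_g$ be generators dual to the disks bounded by $\alpha$. A path in $\Sigma$ transverse to $\alpha$ spells a word in them. The curves of $\beta$ spell relators $R_1,\dots,R_g$ of a presentation of $\pi_1(M)$.

Triangulate each of the $2g$ cutting disks as a cone on its boundary, and each of the two complementary balls as a cone on its boundary sphere. This gives a triangulation $K$ with $O(n+g)$ tetrahedra. For each cone point, choose an edge joining it to $\Sigma$. Every edge of $K$, extended by the chosen edges at those of its ends that are cone points, is homotopic within one of the cones to an edge path in $\Sigma$ of length $O(n+g)$. Push $\alpha$ slightly to one side, and label the edge by the word that this path spells.

It remains to replace $R_1,\dots,R_g$ by relators of length at most three. We shall introduce $O(g^3\log n)$ new generators, each defined by a relator as a product of two earlier generators or their inverses. We do this so that each nonempty $R_j$ is, up to cyclic permutation, the value of a single generator or its inverse. Adding at most $2g$ relators of length one then gives the required presentation.

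An \emph{exchange} is a permutation $T$ of $\{1,\dots,N\}$, together with a partition of this set into intervals $I_a$ on each of which $T$ is a translation, and a word $w_a$ for each index $a$. We call the indices \emph{bands}. Put $J_a=T(I_a)$, and call $\lambda_a=|I_a|$ the \emph{length} of $a$. Each cycle of $T$ \emph{spells} the cyclic product of the words of the intervals it visits.

\begin{claim}\label{exchange}
There is an exchange with $N=2n$ and $d\le16g$ bands, each $w_a$ being some $x_i^{\pm1}$, whose cycles spell the nonempty $R_j$ and their inverses.
\end{claim}

\begin{proof}[Proof of Claim \ref{exchange}]
Cut $\Sigma$ open along $\alpha$. The points of $\alpha\cap\beta$ give $2n$ points on the $2g$ boundary circles. Number them one circle at a time, following the boundary orientation from a base point on each circle. From such a point, follow the arc of $\beta$ to its other end and then cross $\alpha$. This defines $T$, and the crossing supplies a letter $x_i^{\pm1}$.

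The arcs are essential, so they fall into at most $6g-6$ parallel families. The ends of these families form at most $12g-12$ cyclic intervals. Following a parallel family reverses the order of its endpoints, and crossing $\alpha$ reverses the order again. So $T$ is a translation on each piece obtained by cutting these intervals at the $2g$ base points and at the $2g$ places that $T$ carries to base points.
\end{proof}

We now shorten the exchange step by step. Let $I_a$ be the last of the intervals $I$, and let $J_b$ be the last of the intervals $J$. If $a=b$, then $T$ fixes $I_a$ pointwise; record $w_a$ as a relator and delete the band $a$. Otherwise, delete the last $\min(\lambda_a,\lambda_b)$ points and replace $T$ by its first return map to the remaining points. The deleted points are entered from $I_b$ and are sent into $J_a$, so no cycle is lost. The following changes preserve the words that the cycles spell.
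\begin{itemize}
\item If $\lambda_a=\lambda_b$, the band $a$ disappears and $w_b$ becomes $w_bw_a$.
\item If $\lambda_a>\lambda_b$, then $\lambda_a$ decreases by $\lambda_b$, the word $w_b$ becomes $w_bw_a$, and $J_b$ moves to the place just after $J_a$.
\item If $\lambda_b>\lambda_a$, then $\lambda_b$ decreases by $\lambda_a$, the word $w_a$ becomes $w_bw_a$, and $I_a$ moves to the place just after $I_b$.
\end{itemize}
After at most $N$ steps nothing is left, and the word of every cycle has been recorded. At most $d$ steps remove a band, and each needs at most one new generator. In any other step, call the longer band the \emph{winner} and the shorter band the \emph{loser}. A \emph{run} is a maximal sequence of consecutive steps with the same winner.

\begin{claim}\label{cost}
If the length of the winner is $s$ at the start of a run and $e$ at its end, then the words at the end of the run can be defined using $O(d+\log(s/e))$ new generators.
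\end{claim}

\begin{claim}\label{runs}
There are $O(d^2\log N)$ runs.
\end{claim}

\begin{proof}[Proof of Claim \ref{cost}]
By symmetry, suppose the winner is $a$, with $I_a$ last. The bands whose images follow $J_a$ lose in cyclic rotation. Let $S$ be their total length, and suppose the run contains exactly $k$ complete rotations. Then each of their words is multiplied on the right by $w_a^k$ or $w_a^{k+1}$, and no other word changes. Repeated squaring defines the new words with $O(d+\log(k+1))$ generators. The run stops only when the next band in the rotation is at least as long as $a$, so $e\le S$. Hence $s\ge kS+e\ge(k+1)e$.
\end{proof}

\begin{proof}[Proof of Claim \ref{runs}]
Consider $d+1$ successive runs with no band removed between them. Let $s_i$ and $e_i$ be the lengths of the winner at the start and end of the $i$th run. The first loser in run $i+1$ is the winner of run $i$, so $e_{i+1}\le s_{i+1}-e_i$. If $e_i>s_i/2$ for all $i$, it follows that $e_1<e_2<\dots<e_{d+1}$. This is impossible, since some band wins twice and lengths never increase. So one of these runs reduces a length by at least half. This can happen at most $d\log_2N$ times altogether, and a band is removed at most $d$ times.
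\end{proof}

The sum of $\log(s/e)$ over all runs is at most $d\log N$, again because lengths never increase. So Claims \ref{cost} and \ref{runs} bound the number of new generators by $O(d^3\log N)=O(g^3\log n)$.
\end{proof}

\section{Deriving the hyperbolic structure of $M$ from a labelled triangulation of $M$}\label{deriving}

In this section $M$ is hyperbolic, and it is given by a labelled triangulation of size $\ell$. We recover its geometry in three steps, each of which takes moderate time.
\begin{enumerate}
\item Compute a list of representations of $\pi$, at least one of which is geometric.
\item Generate the joined pairs of markers for all of these representations at once, and keep the first representation for which the process stops.
\item Use its joined pairs to list the group elements of small displacement.
\end{enumerate}

\subsection{Obtaining a list of representations}

The use of the representation variety here follows \cite{Ma}.

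\begin{lem}\label{list}
In moderate time one can compute a list $\RR$ of irreducible representations $\pi\to\SL$, at least one of which is geometric. Each has entries in $F(i)$ for some real number field $F$.
\end{lem}

\begin{proof}
Give each generator a matrix with eight real unknowns, and write its inverse as the adjugate matrix. The determinant conditions and the relators give equations of degree at most three. The sum of their squares is a polynomial of degree at most six, in at most $8\ell$ variables, whose real zero set is $\mathrm{Hom}(\pi,\SL)$. Apply Theorem \ref{sampling}.

The holonomy of $M$ lifts to $\SL$ \cite{C}. The conjugacy class of a lift is open in $\mathrm{Hom}(\pi,\SL)$ by local rigidity \cite{W}. It is closed because an irreducible representation is determined up to conjugacy by its traces. So it is a union of components, and one of the computed representations is geometric.

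By Burnside's theorem, a representation is irreducible exactly when its image spans the four-dimensional matrix algebra. The span of the words of length at most $j$ grows strictly with $j$ until it is the span of the whole image. So irreducibility can be tested on words of length at most three. Discard the reducible representations.
\end{proof}

The list $\RR$ has moderate total size. By \eqref{product}, under any member of $\RR$ a word of moderate length has a matrix of moderate size, and so it has moderate displacement.

\subsection{Placing markers}\label{placing}

Let $\rho\in\RR$, and let $f$ be the straight map with $f(\gamma\tilde x)=\rho(\gamma)\rho(\gamma)^*$ for each vertex $x$ of $K$ and each $\gamma\in\pi$. Choose a lift $\sigma$ of each tetrahedron of $K$ that has some $\tilde x$ as a vertex. Suppose an edge of $\sigma$ has its ends mapped to $P$ and $Q$, and let $J\ge0$ be the least integer with $2^J\ge\langle P,Q\rangle$. Give $\sigma$ markers at the positions
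\[
P,\qquad Q,\qquad P+2^jQ\quad(-J\le j\le J).
\]
Do this for all six edges of each chosen lift. Let $\VV_0$ be the resulting set of markers, and let $\VV=\pi\times\VV_0$, with tetrahedra and positions assigned equivariantly.

\begin{lem}\label{markers}
$\VV$ is a system of markers for $f$. The set $\VV_0$ is computed in moderate time, its positions lie within moderate distance of $o$, and one of them is $o$.
\end{lem}

\begin{proof}
The points $P$ and $Q$ are images of $o$ under words of moderate length, so $J$ is moderate. Thus only the covering condition needs proof.

Along the segment from $P$ to $Q$, write $P$ and $Q$ as diagonal matrices $(e^a,e^{-a})$ and $(e^b,e^{-b})$ after an isometry. Then $P+\lambda Q$ has arc length coordinate
\[
\tfrac12\log(e^a+\lambda e^b)-\tfrac12\log(e^{-a}+\lambda e^{-b}).
\]
Its derivative with respect to $\log\lambda$ has absolute value at most $\frac12$. So consecutive points $P+2^jQ$ are less than $1$ apart. If $c=\langle P,Q\rangle$ and $0<\lambda c\le1$, then
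\[
\cosh d(P,P+\lambda Q)\le\frac{1+\lambda c}{\sqrt{1+2\lambda c}}\le\frac{2}{\sqrt3},
\]
so $P+2^{-J}Q$ is within $1$ of $P$. Likewise $P+2^JQ$ is within $1$ of $Q$. Hence every point of the segment is within $1$ of a marker of $\sigma$.

Every point of $f(\sigma)$ lies on a segment between two opposite edges. Each side of a hyperbolic triangle lies within distance $1$ of the other two sides. Applying this twice shows that $f(\sigma)$ lies within distance $2$ of its edges. Since $r>3$, the balls cover $f(\sigma)$.
\end{proof}

\subsection{Bounding the heights of short elements}

Rule (J2) multiplies group elements that are themselves the results of earlier multiplications. So \eqref{product} alone would allow their matrices to grow far beyond moderate size. The next proposition rules this out.

\begin{prop}\label{heights}
Let $\rho_0\in\RR$ be geometric, and suppose $\rho_0(\gamma)$ has moderate displacement. Then $\rho(\gamma)$ has moderate size for every $\rho\in\RR$.
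\end{prop}

\begin{proof}
We bound the traces first.

\begin{claim}\label{power}
If $\delta\in\pi$ is nontrivial and $\rho_0(\delta)$ has moderate displacement, then some power $\delta^k$ with $k\neq0$ is conjugate to a word of moderate length.
\end{claim}

\begin{proof}[Proof of Claim \ref{power}]
Use the straight map $f$ and the markers belonging to $\rho_0$. The map $f$ descends to a homotopy equivalence $M\to\HH/\rho_0(\pi)$, so it is proper and has degree $\pm1$. Let $W$ be the open $1$-neighborhood of the axis of $\rho_0(\delta)$. Each component of $f^{-1}(W)$ maps properly to $W$, and the degrees of these maps sum to $\pm1$. So some component $U$ maps onto $W$. In particular, $U$ meets infinitely many tetrahedra.

Each tetrahedron that meets $f^{-1}(W)$ has a marker within $r+1$ of the axis. After translation by a power of $\delta$, this marker is within $r+1$ of a fixed segment of the axis whose length is the translation length of $\rho_0(\delta)$. That length is moderate, so the $(r+1)$-neighborhood of the segment is covered by moderately many balls of radius $r+2$. By Lemmas \ref{orbits} and \ref{markers}, each of these balls contains moderately many markers. Hence the tetrahedra meeting $f^{-1}(W)$ fall into a moderate number $m$ of $\langle\delta\rangle$-orbits.

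Since $U$ is open and connected, any two tetrahedra meeting $U$ are connected by a chain of such tetrahedra in which consecutive ones share a face. As there are infinitely many of them, there is a chain of $m+1$ distinct ones. It contains both $\sigma$ and $\delta^k\sigma$ for some $\sigma$ and some $k\neq0$. So a vertex of $\sigma$ is connected to its translate under $\delta^k$ by a path of at most $m+1$ edges. The labels along this path spell a conjugate of $\delta^k$.
\end{proof}

For $\delta$ as in Claim \ref{power}, the trace of $\rho(\delta^k)$ has moderate height by \eqref{product}. If $\mu$ is an eigenvalue of $\rho(\delta)$, then $\mu^k$ is a root of $z^2-\tr\rho(\delta^k)\,z+1$. Therefore
\[
h(\mu)\le h(\mu^k)\le h(\tr\rho(\delta^k))+\log2 .
\]
It follows that $\tr\rho(\delta)=\mu+\mu^{-1}$ has moderate height. This also holds if $\delta$ is trivial.

Since $\rho$ is irreducible, there are words $u_1,\dots,u_4$ of length at most three whose images form a basis of the matrix algebra. Each $\rho_0(\gamma u_j)$ has moderate displacement, so each number $\tr(\rho(\gamma)\rho(u_j))$ has moderate height. The trace form is nondegenerate. So the entries of $\rho(\gamma)$ are the unique solution of four linear equations whose coefficients have moderate height, and by Cramer's rule they have moderate height as well.
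\end{proof}

\subsection{Selecting a geometric representation}

We store an element $\gamma\in\pi$ as the list of matrices $\rho(\gamma)$ for $\rho\in\RR$. Some member of $\RR$ is faithful, so two elements are equal exactly when their lists agree. Thus we can compute exactly in $\pi$ before we know which members are faithful.

For a given $\rho\in\RR$, record an orbit of joined pairs as a triple $(u,\gamma,v)$, where $u,v\in\VV_0$ and $u$ is joined to $\gamma v$.

\begin{prop}\label{select}
In moderate time one can find a geometric $\rho_0\in\RR$, together with the triples of all its joined pairs.
\end{prop}

\begin{proof}
For each $\rho\in\RR$, consider the following process. Begin with the triples supplied by (J1), whose group elements are words of moderate length. Then examine each ordered pair of triples of the form $(u,\gamma,v)$, $(v,\delta,w)$ found so far. Add $(u,\gamma\delta,w)$ if it is new and $u$ is near $\gamma\delta w$. Stop when all such pairs have been examined. If the process stops, then it has found every orbit of joined pairs, and Theorem \ref{folding} shows that $\rho$ is geometric.

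Suppose $\rho$ is geometric. For fixed $u,v\in\VV_0$, Lemma \ref{orbits} shows that $u$ is near $\gamma v$ for only moderately many $\gamma$. So the number of triples is moderate. The positions of $u$ and $v$ are within moderate distance of $o$, so each such $\rho(\gamma)$ has moderate displacement. By Proposition \ref{heights}, the stored list for $\gamma$ has moderate size. So each examination takes moderate time, and the process stops in moderate time.

Now run the processes for all members of $\RR$ in turn, one bit operation at a time, until one of them stops. There are moderately many processes, and at least one belongs to a geometric representation. So the total time is moderate.
\end{proof}

\subsection{Locating the short elements}

Let $\rho_0$ be as in Proposition \ref{select}, and put $\Gamma=\rho_0(\pi)$. By Lemma \ref{orbits} we can fix a number $\Delta=O(\ell)$, depending only on $\ell$, that is at least $r+1$ and at least the diameter of $M$. We choose it so that $\cosh\Delta$ is an integer, which allows exact comparison of distances with multiples of $\Delta$. Let $\Gamma(R)$ be the set of elements of $\Gamma$ with displacement at most $R$.

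\begin{lem}\label{short}
Each of the following can be done in moderate time.
\begin{enumerate}
\item List $\Gamma(5\Delta)$.
\item Given an invertible matrix $A$ of moderate size over $F(i)$, for a real number field $F$ with a description of moderate size, decide whether $A$ is a scalar multiple of an element of $\Gamma$.
\item Compute the degree of the straight map $f$.
\end{enumerate}
Moreover, $\Gamma(3\Delta)$ generates $\Gamma$.
\end{lem}

\begin{proof}
Let $v_0\in\VV_0$ have position $o$, and let $v$ be any marker within $5\Delta$ of $o$. By Theorem \ref{folding}, the segment from $o$ to the position of $v$ is covered by balls $B_u$, and markers whose balls meet are joined. So $v_0$ is connected to $v$ by a chain of joined markers, all within $5\Delta+r\le6\Delta$ of $o$. A breadth first search from $v_0$, confined to this radius, therefore finds $v$. The search visits moderately many markers by Lemma \ref{orbits}, and their group elements have moderate size by Proposition \ref{heights}. The markers $\gamma v_0$ among them give (1).

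For (2), suppose $y\in\HH$ and $d(o,y)>2\Delta$. The point at distance $2\Delta$ from $o$ on the segment from $o$ to $y$ is within $\Delta$ of some $\gamma o$. Then $\gamma\in\Gamma(3\Delta)$ and
\[
d(o,\gamma^{-1}y)\le d(o,y)-\Delta .
\]
So we can multiply $A$ on the left by elements of $\Gamma(3\Delta)$, lowering its displacement by at least $\Delta$ each time, until the displacement is at most $2\Delta$. The initial displacement is moderate. Hence so is the number of steps, and by \eqref{product} so is the size of each product. It remains only to compare the last product with the elements of $\Gamma(3\Delta)$. Applied to the elements of $\Gamma$, the same argument shows that $\Gamma(3\Delta)$ generates.

For (3), each tetrahedron whose image meets the unit ball about $o$ has a marker within $r+1$ of $o$. So these tetrahedra were all found in the search. Choose a rational point $y$ of the ball that lies on none of the images of their faces. (Each such image lies in a plane, and a plane contains at most three points of a twisted cubic, so moderately many trials along a twisted cubic suffice.) The degree is the signed number of tetrahedra whose images contain $y$, which is found from the signs of $4\times4$ determinants.
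\end{proof}

Complex conjugation acts on $\HH$ as a reflection fixing $o$. So, after replacing $\rho_0$ by its complex conjugate if necessary, we may assume that $f$ has degree $+1$. By Mostow rigidity, $\HH/\Gamma$ is then a copy of $M$ with its given orientation.

\subsection{Comparing two manifolds}

\begin{prop}\label{compare}
Suppose closed oriented hyperbolic 3-manifolds $M$ and $M'$ are given by labelled triangulations of size at most $\ell$. In time $2^{O(\ell)}$ one can compute a list of matrices representing all the orientation preserving isometries from $M$ to $M'$. In particular, one can decide whether there is an orientation preserving homeomorphism from $M$ to $M'$.
\end{prop}

\begin{proof}
Compute the groups $\Gamma$ and $\Gamma'$ as above, using the same $\Delta$ for both, and pass to the compositum of their fields. By Mostow rigidity, there is an orientation preserving homeomorphism exactly when there is an orientation preserving isometry. Such an isometry lifts to a matrix $H$ with
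\begin{equation}\label{conjugate}
H(\pm\Gamma)H^{-1}=\pm\Gamma'.
\end{equation}
After multiplying $H$ on the left by an element of $\Gamma'$, we may assume that its displacement is at most $\Delta$.

Since $\Gamma(3\Delta)$ generates $\Gamma$, it contains elements $A$ and $B$ that do not commute. In a discrete group without parabolics, two loxodromic elements that share one fixed point share both, and so they commute. Hence $A$ and $B$ have no common eigenvector. The matrices $A'=HAH^{-1}$ and $B'=HBH^{-1}$ lie in $\pm\Gamma'(5\Delta)$.

So for each of the moderately many pairs $A',B'\in\pm\Gamma'(5\Delta)$, solve the linear equations
\[
HA=A'H,\qquad HB=B'H .
\]
The kernel of a solution is invariant under $A$ and $B$, so a nonzero solution is invertible. By Schur's lemma it is unique up to a scalar, and it can be taken to have moderate size. Use Lemma \ref{short}(2) to test whether $H$ conjugates the generators of $\Gamma$ into $\pm\Gamma'$, and whether $H^{-1}$ conjugates the generators of $\Gamma'$ into $\pm\Gamma$. The solutions that pass satisfy \eqref{conjugate}, and every orientation preserving isometry is represented among them.
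\end{proof}

\subsection{Comparing two hyperbolic links}

\begin{cor}
Given diagrams with at most $c$ crossings of hyperbolic links $L$ and $L'$ in $S^3$, one can decide in time $2^{O(c)}$ whether $L$ and $L'$ are isotopic as unoriented links.
\end{cor}

\begin{proof}
Fix an orientation of $L$, and try in turn each of the at most $2^c$ orientations of $L'$. Let $M$ and $M'$ be the five-fold cyclic branched covers of the oriented links, with generating deck transformations $\tau$ and $\tau'$. The links are isotopic exactly when, for some orientation of $L'$, an orientation preserving homeomorphism from $M$ to $M'$ conjugates $\langle\tau\rangle$ to $\langle\tau'\rangle$. By the orbifold theorem \cite{BP}, five-fold cyclic branched covers of hyperbolic links are hyperbolic, and their deck groups act by isometries. By Mostow rigidity for the quotient orbifolds, it is therefore enough to look for an isometry with this property.

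There is a triangulation of $S^3$ with $O(c)$ tetrahedra that has $L$ in its 1-skeleton \cite{HLP}. After a barycentric subdivision it lifts to a triangulation of $M$ on which $\tau$ acts simplicially. Label it as in Lemma \ref{from triangulation}, and take a base vertex on the branch set. Then $\tau_*$ sends each generator of $\pi$ to a word of length $O(c)$. There is a matrix $T$, unique up to a scalar, with $T\rho_0(\gamma)T^{-1}=\pm\rho_0(\tau_*\gamma)$ for all $\gamma$. As in the proof of Proposition \ref{compare}, it is found by solving linear equations for two noncommuting generators, trying the four choices of sign and checking the result on the other generators. Find $T'$ in the same way.

Finally, for each $H$ listed by Proposition \ref{compare}, use Lemma \ref{short}(2) to test whether $HTH^{-1}(T')^{-j}$ is a scalar multiple of an element of $\Gamma'$ for some $j\in\{1,2,3,4\}$. This holds exactly when the isometry represented by $H$ conjugates one deck group to the other.
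\end{proof}

\end{document}
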